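# Malnormal rank and random covers of hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of finite covers of a closed hyperbolic manifold that have nearly optimal spectral gap, in terms of the malnormal subgroups of its fundamental group. It follows that the theorem of Magee, Puder and van Handel on uniformly random covers of surfaces is false in every dimension $n\ge3$. It fails for some finite cover of every closed hyperbolic 3-manifold, and for some finite cover of every closed arithmetic hyperbolic manifold of simplest type and dimension at least 4.

---

Let $M=\Gamma\backslash\mathbb H^n$ be a closed connected hyperbolic manifold and put $\rho=(n-1)/2$, so that $\rho^2$ is the bottom of the spectrum of the Laplacian on $\mathbb H^n$. Each homomorphism $\sigma\colon\Gamma\to S_N$ defines a cover of degree $N$,
$$M_\sigma=\Gamma\backslash(\mathbb H^n\times\{1,\dots,N\}).$$
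A *random cover* is obtained by choosing $\sigma$ uniformly in $\operatorname{Hom}(\Gamma,S_N)$. There are two natural questions as $N\to\infty$. Does a random cover look like $\mathbb H^n$ near most of its points, that is, does it converge to $\mathbb H^n$ in the sense of Benjamini and Schramm? And are its new eigenvalues, those not lifted from $M$, all at least $\rho^2-o(1)$?

For graphs the second question is answered by the theorems of Friedman [Fr] and Bordenave–Collins [BC]. For closed orientable surfaces both answers are yes. The first is due to Magee and Puder [MP]. The second is due to Magee, Puder and van Handel [MPvH], after the bound $3/16$ of [MNP].

Finding such permutation models for other manifold groups is one of the main problems in the theory of strong convergence; see [Ma], [vH]. The published work in dimension three that I know concerns torus knot complements, which are not hyperbolic [BP], or covers designed to factor through a virtually free group, which are not uniformly distributed [HPRT]. We show that both answers can be no in every dimension $n\ge3$. The proof compares two invariants of $\Gamma$.

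**Definition.** A subgroup $B\le\Gamma$ is *malnormal* if each $g\ne1$ fixes at most one point of $\Gamma/B$. The *malnormal rank* $\operatorname{mr}(\Gamma)$ is the least size of a subset of $\Gamma$ that lies in no proper malnormal subgroup. The *corank* $\operatorname{cr}(\Gamma)$ is the largest rank of a free quotient of $\Gamma$.

Clearly
$$|\operatorname{Hom}(\Gamma,S_N)|\ge (N!)^{\operatorname{cr}(\Gamma)}.\tag1$$
The malnormal rank bounds from above the number of covers that resemble $\mathbb H^n$.

**Theorem 1.** *Let $M=\Gamma\backslash\mathbb H^n$ be closed, $n\ge2$. There is $\varepsilon>0$ such that, for every $N$, all but at most $(N!)^{\operatorname{mr}(\Gamma)+1}$ homomorphisms $\sigma\colon\Gamma\to S_N$ have the following properties.*

(i) *The injectivity radius of $M_\sigma$ is at most $1/\varepsilon$ on a set of volume at least $\varepsilon\operatorname{vol}(M_\sigma)$.*

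(ii) *The Laplacian of $M_\sigma$ has at least $\varepsilon N$ eigenvalues, counted with multiplicity, in $[0,\rho^2-\varepsilon]$.*

For large $N$, property (ii) forces new eigenvalues in $[0,\rho^2-\varepsilon]$. By (1), both questions therefore have a negative answer as soon as $\operatorname{cr}(\Gamma)\ge\operatorname{mr}(\Gamma)+2$. Three examples show what is needed to achieve this.

**Example A.** Let $M$ be an orientable surface of genus $g$. The Frobenius formula gives $|\operatorname{Hom}(\Gamma,S_N)|\ge(N!)^{2g-1}$. Theorem 1 and [MP] then imply $\operatorname{mr}(\Gamma)\ge2g-2$, whereas $\operatorname{cr}(\Gamma)=g$.

**Example B.** If $\psi\colon\Gamma\to\mathbb Z$ is onto with finitely generated kernel, the groups $\psi^{-1}(k\mathbb Z)$ have bounded rank. Their malnormal ranks are bounded, but so are their coranks. We shall use homomorphisms $\psi$ that only just fail to have a finitely generated kernel.

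**Example C.** Suppose $M$ contains $k$ disjoint two-sided totally geodesic hypersurfaces with connected complement. Then $\operatorname{cr}(\Gamma)\ge k$. Each of the $k$ stable letters conjugates a nontrivial element of the fundamental group of the complement into that group. So a malnormal subgroup containing that group is all of $\Gamma$. Stable letters raise the corank at no cost in malnormal rank.

Recall that an arithmetic hyperbolic manifold is of *simplest type* if it is defined by a quadratic form over a totally real field. Closed ones exist in all dimensions, and in even dimensions every arithmetic manifold is of this type.

**Theorem 2.** *Let $M_0=\Gamma_0\backslash\mathbb H^n$ be closed. Assume that $n=3$, or that $n\ge4$ and $M_0$ is arithmetic of simplest type. Then there are a subgroup $\Delta\le\Gamma_0$ of finite index and a surjection $\psi\colon\Delta\to\mathbb Z$ such that the groups $\Delta_k=\psi^{-1}(k\mathbb Z)$ satisfy*
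$$\operatorname{mr}(\Delta_k)=O(1),\qquad \operatorname{cr}(\Delta_k)\ge k-O(1).$$

Taking $k$ large and combining Theorems 1 and 2 with (1) gives the main result.

**Theorem 3.** *Let $M_0$ be as in Theorem 2 and let $J\ge1$. There are a finite cover $M$ of $M_0$ and $\varepsilon>0$ such that, for every $N$, a random cover of $M$ of degree $N$ satisfies* (i) *and* (ii) *with probability at least $1-(N!)^{-J}$.*

The same holds for uniformly random connected covers, with probability at least $1-N(N!)^{-J}$. To see this, send one free generator in (1) to an $N$-cycle. By the induction principle of [Ma, §3], it also follows that uniformly random permutation representations of $\pi_1M$, restricted to functions of mean zero, do not converge strongly to the regular representation.

Theorem 3 does not decide what happens for $M_0$ itself. It also concerns only typical covers, so it does not conflict with the conjecture of Magee and Thomas [MT] that some hyperbolic 3-manifolds of growing volume have asymptotically optimal gap.

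We turn to the proofs. The count in Theorem 1 uses the weak normality conditions of Popa [Po] and Peterson–Thom [PT]. It is modelled on their use for cost and sofic dimension; see [Ga], [DKP]. To obtain (ii) we pass spectrum from a limiting subgroup to the finite-index subgroups that approximate it, as in [BLS, Theorem 1(i)].

**Proof of Theorem 1.** Let $\Lambda_0$ be generated by $m=\operatorname{mr}(\Gamma)$ elements lying in no proper malnormal subgroup. Consider finite chains $\Lambda_i=\langle\Lambda_{i-1},g_i\rangle$ in which
$$u_i\in\Lambda_{i-1}\quad\text{and}\quad g_iu_ig_i^{-1}\in\Lambda_{i-1}\quad\text{for some }u_i\ne1.$$
The subgroups reached by such chains form a directed family. Its union is malnormal, hence equal to $\Gamma$. Since $\Gamma$ is finitely generated, some chain ends with $\Lambda_p=\Gamma$. We may take $p\ge1$.

Given $\sigma$ on $\Lambda_{i-1}$, the permutation $\sigma(g_i)$ is determined by its values at one point of each cycle of $\sigma(u_i)$. So the number of $\sigma$ for which every $\sigma(u_i)$ has at most $N/2p$ cycles is at most
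$$(N!)^mN^{N/2}\le(N!)^{m+1}.$$
For any other $\sigma$, some $\sigma(u_i)$ has more than $N/4p$ cycles of length at most $4p$. Then $u=u_i^{(4p)!}\neq1$ fixes more than $N/4p$ points. There are only $p$ possibilities for $u$, so (i) follows.

Suppose that (ii) does not hold for all these $\sigma$ with a uniform $\varepsilon$. Then there are $u\ne1$ and $\sigma_j\colon\Gamma\to S_{N_j}$ such that $u$ fixes at least $N_j/4p$ points, while $M_{\sigma_j}$ has fewer than $N_j/j$ eigenvalues in $[0,\rho^2-1/j]$. Let $\mu_j$ be the law of the stabilizer of a uniformly chosen point. After passing to a subsequence, $\mu_j$ converges to a conjugation-invariant probability measure $\mu$ on the compact space of subgroups of $\Gamma$, and $\mu\{H:u\in H\}\ge1/4p$.

Gekhtman and Levit [GL, Theorem 1.1] proved that an almost surely infinite invariant random subgroup of $\Gamma$ has critical exponent $\delta(H)>\rho$ almost surely. The bottom of the spectrum of $H\backslash\mathbb H^n$ is then $\delta(H)(2\rho-\delta(H))<\rho^2$ [Su]. Apply this to $\mu$ conditioned on $H\ne1$. We obtain $H$ in the support of $\mu$ and $f\in C_c^\infty(\mathbb H^n)$ such that $\sum_{h\in H}f\circ h$ has Rayleigh quotient $\lambda<\rho^2$ on $H\backslash\mathbb H^n$.

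The norm and energy of this function depend only on $H\cap E$, where $E$ is the finite set of $g\in\Gamma$ with $g\operatorname{supp}f\cap\operatorname{supp}f\ne\emptyset$. The set $\{H':H'\cap E=H\cap E\}$ is open and closed and has positive $\mu$-measure. Hence there is $c>0$ such that, for large $j$, at least $cN_j$ points $y$ have their stabilizer in this set.

For each such $y$, push $f$ forward from $\mathbb H^n\times\{y\}$ to $M_{\sigma_j}$. The resulting function has Rayleigh quotient $\lambda$. The functions attached to $y$ and $y'$ have disjoint supports unless $y'\in\sigma_j(E)y$. By the minimax principle, $M_{\sigma_j}$ has at least $cN_j/|E|$ eigenvalues in $[0,\lambda]$. This is a contradiction for large $j$. ∎

The two cases of Theorem 2 need different arguments. In both, $\Gamma_0$ is virtually compact special and its quasiconvex subgroups are separable [Ag2], [BHW], [W]. By Minasyan's theorem [Mi], every product of finitely many quasiconvex subgroups is then closed in the profinite topology. For $n=3$ all finitely generated subgroups are separable [Ag2].

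For $n\ge4$ we shall make $\psi$ vanish on one hypersurface and fiber many others. Closed hyperbolic manifolds of dimension $n-1\ge3$ have first $L^2$-Betti number zero, so the following form of Kielak's theorem applies to the hypersurfaces. It uses Agol's RFRS condition, which virtually special groups virtually satisfy [Ag1].

**Lemma 1.** *Let $Q$ be finitely generated and virtually RFRS. Let $P_1,\dots,P_m\le Q$ be infinite groups with finite classifying spaces and $b_1^{(2)}(P_i)=0$. There are a subgroup $H\le Q$ of finite index and $\chi\colon H\to\mathbb Z$ whose restriction to every $H\cap qP_iq^{-1}$, $q\in Q$, is nonzero with finitely generated kernel.*

**Proof.** Passing to a finite-index subgroup and enlarging the list, we may assume that $Q$ is RFRS. Theorem 5.2 of [Ki] gives the following. If a complex of finitely generated free $\mathbb QQ$-modules has vanishing $L^2$-Betti numbers in degrees 0 and 1, then there are $H\le Q$ of finite index and a nonempty open set of $\chi\in H^1(H;\mathbb R)$ for which its homology over the Novikov rings $\widehat{\mathbb QH}^{\pm\chi}$ vanishes in these degrees.

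Apply this to the sum of the complexes induced from finite free resolutions of $\mathbb Q$ over the $P_i$. Choose $\chi$ rational and rescale it to be integral. Decomposing over double cosets gives $H_j(P;\widehat{\mathbb QH}^{\pm\chi})=0$ for $j=0,1$ and each $P=H\cap qP_iq^{-1}$. The series supported on $P$ form a direct summand as a $P$-module, so $H_j(P;\widehat{\mathbb QP}^{\pm\chi})=0$. The case $j=0$ gives $\chi|_P\ne0$. The case $j=1$ gives a finitely generated kernel, by Sikorav's criterion (see [Ki, §3]). ∎

Let $\Gamma_0$ be of simplest type. Call a hyperplane *rational* if its stabilizer in $\Gamma_0$ acts cocompactly on it. Rational hyperplanes are dense among all hyperplanes. The limit set of the intersection of two quasiconvex subgroups is the intersection of their limit sets. Hence two rational hyperplanes that meet have an infinite common stabilizer, and two that are disjoint have disjoint boundary spheres. A *chain* is a finite sequence of hyperplanes, each meeting the next.

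**Lemma 2.** *There is a union $\mathcal A$ of finitely many $\Gamma_0$-orbits of rational hyperplanes such that any two members of $\mathcal A$ are joined by infinitely many chains in $\mathcal A$, no two of which share an intermediate term.*

**Proof.** Work in the upper half-space. Let $\mathcal U$ be the open set of hyperplanes whose boundary sphere has centre within $1/10$ of $0$ and radius within $1/10$ of $1$. For each isometry $g$, the set $g\mathcal U$ contains a rational hyperplane, and it contains the same one for all nearby $g$. By cocompactness, there is a union $\mathcal A$ of finitely many orbits that meets every $g\mathcal U$.

Given $A,A'\in\mathcal A$, choose distinct finite points $\xi\in\partial A$ and $\xi'\in\partial A'$. Divide the segment $[\xi,\xi']$ into steps of equal length $r$. At each division point, including the ends, choose a member of $\mathcal A$ with centre within $r/10$ of that point and radius within $r/10$ of $r$. Consecutive spheres cross. For small $r$, the first crosses $\partial A$ and the last crosses $\partial A'$. Let $r$ tend rapidly to zero. ∎

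**Proof of Theorem 2 for $n\ge4$.** Fix $\mathcal A$ as in Lemma 2 and a rational hyperplane $W$. By separability we may replace $\Gamma_0$ by a finite-index subgroup so that no element exchanges the sides of $W$, and distinct members of $\mathcal A$ in the same orbit are disjoint. Let $d$ be the number of orbits in $\mathcal A$. A set of pairwise meeting members then has at most $d$ elements.

By cocompactness there are $L_0\le L_1\le L_2$ with the following properties at every $x\in\mathbb H^n$.

(a) At least $d+1$ members of $\mathcal A$ meet the open ball $B(x,L_0)$.

(b) Any two of these are joined by $d+1$ chains with no intermediate term in common, all of whose terms meet $B(x,L_1)$.

(c) If two disjoint members meet $B(x,L_1)$, then every hyperplane meeting both of them meets $B(x,L_2)$.

For (c), there are finitely many such pairs modulo $\Gamma_0$. A sequence of hyperplanes that met both and left every compact set would accumulate at a common boundary point of the two.

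Let $C$ be the stabilizer of $W$. By separability choose $\Gamma_1\supset C$ of finite index such that distinct hyperplanes in $\Gamma_1W$ are more than $2L_2$ apart.

*Few members of $\mathcal A$ need be removed.* Let $V_1,\dots,V_p$ represent the $C$-orbits of members of $\mathcal A$ that meet $W$, and let $S_i$ be the stabilizer of $V_i$ in $\Gamma_1$. The set
$$\{g\in\Gamma_1:d(V_i,gV_j)\le2L_1\}$$
is a finite union of double cosets $S_ifS_j$. By Minasyan's theorem there is a normal subgroup $\Gamma_2\le\Gamma_1$ of finite index such that, for all $i,j$ and each of these $f$,
$$f\in S_iCS_j\Gamma_2\ \Longrightarrow\ f\in S_iCS_j.\tag2$$
Call a member of $\mathcal A$ *removed* if it meets a hyperplane of $\Gamma_2W$, and a *survivor* otherwise.

Two removed hyperplanes within $2L_1$ of each other form a $\Gamma_1$-translate of a pair $(V_i,gV_j)$ with $g\in C\Gamma_2$. By (2), $g=scs'$ with $s\in S_i$, $c\in C$, $s'\in S_j$. Both $V_i$ and $gV_j$ then meet $sW$. In view of (c), if $d(x,\Gamma_1W)\ge L_2$, the removed hyperplanes meeting $B(x,L_1)$ meet pairwise. Thus
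$$d(x,\Gamma_1W)\ge L_2\ \Longrightarrow\ \text{at most $d$ removed hyperplanes meet }B(x,L_1).\tag3$$

For such $x$, properties (a), (b) and (3) show that some survivor meets $B(x,L_0)$, and that all those that do are joined by chains of survivors. So $x$ determines a chain component of the set of survivors, and this component is locally constant in $x$.

Call the components of $\mathbb H^n\setminus\Gamma_1W$ *chambers*. In each chamber the set $\{d(x,\Gamma_1W)\ge L_2\}$ is nonempty and connected, because the $L_2$-collars of the walls are disjoint. Hence every chamber determines a chain component of survivors, and this assignment is $\Gamma_2$-equivariant.

*The homomorphism.* The group $C_2=C\cap\Gamma_2$ is quasiconvex and malnormal in $\Gamma_2$. Let $P_1,\dots,P_m$ be the stabilizers in $\Gamma_2$ of representatives of the orbits of survivors. They are quasiconvex and meet every $\Gamma_2$-conjugate of $C_2$ trivially.

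We use two results on the quotient $Q=\Gamma_2/\langle\!\langle C'\rangle\!\rangle$, where $C'$ is a sufficiently deep normal subgroup of finite index in $C_2$. By Wise's malnormal special quotient theorem, $Q$ is virtually special [W], [AGM2]. By [AGM1, §4], each $P_i$ injects into $Q$.

Apply Lemma 1 to $Q$ and the images of the $P_i$. Let $\Delta\le\Gamma_2$ be the preimage of $H$, and let $\psi$ be the pullback of $\chi$, scaled to be onto $\mathbb Z$. Since $C_2$ has finite image in $Q$, $\psi$ vanishes on the $\Delta$-stabilizer of each hyperplane in $\Gamma_2W$. On the $\Delta$-stabilizer of each survivor, $\psi$ is nonzero with finitely generated kernel.

*The corank.* Let $\Delta$ act on the tree dual to $\Gamma_2W$. As $\psi$ kills edge stabilizers, $\Delta_k$ has at least $k$ orbits of edges. Each component of $\mathbb H^n\setminus\Gamma_2W$ contains a survivor, so $\psi$ is nonzero on each vertex stabilizer. Hence $\Delta_k$ has $O(1)$ orbits of vertices. It surjects onto the fundamental group of the quotient graph, which is free of rank at least $k-O(1)$.

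*The malnormal rank.* Likewise $\Delta_k$ has $O(1)$ orbits of survivors, and their stabilizers in $\Delta_k$ have $O(1)$ generators. Let $B\le\Delta_k$ be a malnormal subgroup containing the stabilizers of a set of orbit representatives. It suffices to show that $B=\Delta_k$.

The stabilizer of any survivor fixes exactly one point of $\Delta_k/B$. Call this point the colour of the survivor. Survivors that meet have a nontrivial common stabilizer, so they have the same colour. Thus the chambers are coloured, equivariantly. Two adjacent chambers are preserved by a common nontrivial element of $\Delta_k$, so they too have the same colour. All chambers therefore have one colour, which is fixed by $\Delta_k$. Hence $B=\Delta_k$. ∎

In dimension three the hypersurfaces do not fiber. We instead start from a fibration of the whole manifold and alter its cohomology class until it vanishes on one closed orbit of the suspension flow. For related uses of this flow, see Cooper–Long–Reid [CLR] and Liu [Li].

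Let $\Gamma$ be the group of a closed orientable hyperbolic 3-manifold and let $\phi\colon\Gamma\to\mathbb Z$ be onto. Choose a Lipschitz function $\Phi$ on $\mathbb H^3$ with $\Phi(gx)=\Phi(x)+\phi(g)$. Fix a finite set $E\subset\phi^{-1}(1)$ and a point $x_0$. Call $g\in\Gamma$ *positive* if
$$g=h\,e_1\cdots e_m\,h^{-1},\qquad h\in\Gamma,\quad e_i\in E,\quad m\ge1.\tag4$$

Extend the sequence $(e_i)$ periodically. The points $he_1\cdots e_jx_0$ form a $g$-invariant bi-infinite sequence with bounded steps, along which $\Phi$ increases by 1 at each step. This sequence is a quasigeodesic with constants independent of $g$. By the Morse lemma, the axis of $g$ passes within a uniform distance of $hx_0$. Moreover there are $\kappa,D>0$ such that
$$\Phi(z')-\Phi(z)\ge\kappa\,d(z,z')-D\tag5$$
whenever $z$ precedes $z'$ on the oriented axis of a positive element.

**Lemma 3.** *Let $\gamma\in\Gamma$ with $\phi(\gamma)>0$. There are a subgroup $\Gamma'\le\Gamma$ of finite index, a power $a=\gamma^m\in\Gamma'$ with $m\ge1$, and a homomorphism $\psi\colon\Gamma'\to\mathbb Z$ with the following properties: $\psi(a)=0$, and $\psi(g)>0$ for every positive $g\in\Gamma'$ that is not conjugate in $\Gamma'$ to a power of $a$.*

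**Proof.** By Kahn–Markovic [KM] (see [BW]), there is a closed quasi-Fuchsian surface group $C\le\Gamma$ whose limit circle separates the endpoints of the axis $\ell$ of $\gamma$. Let $Y$ be the convex hull of this circle. Its complement has two sides $X^\pm$, with $\ell$ running from $X^-$ to $X^+$. We may assume that $C$ preserves each side. Fix $o\in\ell\cap Y$.

The Gromov products $(y|z)_o$ with $y\in Y$ and $z\in\ell$ are bounded by some $b$. Put $\beta=b+\delta_0$, where $\delta_0$ is the four-point hyperbolicity constant of $\mathbb H^3$. Suppose a broken geodesic $y_0,\dots,y_p$ has Gromov products at most $b$ at its corners, and all its segments except possibly the first and last are longer than $2\beta$. Induction gives $(y_0|y_{i+1})_{y_i}\le\beta$, and hence
$$d(y_0,y_p)\ge\sum_i d(y_i,y_{i+1})-2\beta(p-1).\tag6$$

Let $a$ be a large power of $\gamma$, with translation length $l$. For $j\ne0$, $y\in Y$ and $y'\in a^jY$, inequality (6) gives
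$$d(y,y')\ge d(y,o)+|j|\,l+d(a^jo,y')-4\beta.\tag7$$
So $[y,y']$ passes within a constant $R$, independent of $a$, of $o$ and of $a^jo$. It does so in that order once $l>4\beta+2R$. Fix $a$ with this property and with
$$\phi(a)>D_1:=2D+2R\operatorname{Lip}(\Phi).$$

Suppose that $z\in hY$ precedes $z'\in ha^jY$ on the axis of a positive element, where $h\in\Gamma$ and $j\ne0$. Cut $[z,z']$ at points within $R$ of $ho$ and $ha^jo$. On the middle piece $\Phi$ changes by $j\phi(a)$, up to an error of $2R\operatorname{Lip}(\Phi)$. On each of the three pieces it changes by at least $-D$, by (5). Therefore
$$j>0\qquad\text{and}\qquad\Phi(z')-\Phi(z)\ge j\phi(a)-D_1.\tag8$$

Choose $L\ge l$ with $\kappa L-D>\phi(a)+D_1$. Choose $C_0\le C$ of finite index with
$$d(o,co)>2L+8\beta\qquad(1\ne c\in C_0).\tag9$$
An element $h\in\langle C_0,a\rangle$ outside $C_0\langle a\rangle C_0$ has the form $c_0a^{j_1}c_1\cdots a^{j_p}c_p$, with $p\ge2$, all $j_i\ne0$, and $c_1,\dots,c_{p-1}\ne1$. Join a point of $Y$ to a point of $hY$ through $c_0o$, $c_0a^{j_1}o$, $c_0a^{j_1}c_1o$, and so on. By (6) and (9), $d(Y,hY)>L$.

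The set $\{h\in\Gamma:d(Y,hY)\le L\}$ is a finite union of double cosets of $C_0$. By separability there is thus $\Gamma'\supset\langle C_0,a\rangle$ of finite index such that
$$h\in\Gamma',\ d(Y,hY)\le L\ \Longrightarrow\ h\in C_0\langle a\rangle C_0.\tag{10}$$
By (7) and (10), the stabilizer of $Y$ in $\Gamma'$ is $C_0$. Call the sets $hY$, $h\in\Gamma'$, *walls*, and put
$$\theta(g)=\sum_{h\in\Gamma'/C_0}\big(1_{hX^+}(gx)-1_{hX^+}(x)\big).$$
The sum is finite and independent of $x$, and it defines a homomorphism $\theta\colon\Gamma'\to\mathbb Z$. Set $\psi=\phi-\phi(a)\theta$.

By (10), a wall meeting $[o,ao]$ is $Y$ or has the form $ca^jY$ with $c\in C_0$, $j\ne0$. In the second case (6) and (9) force $c=1$. The sum over the walls $a^jY$ telescopes to $\theta(a)=1$. Hence $\psi(a)=0$.

Now let $g\in\Gamma'$ be positive, and take $x$ on its axis. Each $\langle g\rangle$-orbit of walls contributes a telescoping sum to $\theta(g)$. The contribution is at most 1, and it is 0 if the orbit is finite or misses the axis. Let $q$ be the number of infinite orbits meeting the axis, so that $\theta(g)\le q$. If $q=0$, then $\psi(g)=\phi(g)>0$.

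Otherwise list the walls in these $q$ orbits as $Y_i$, $i\in\mathbb Z$, with points $z_i\in Y_i$ in order along the axis, so that $Y_{i+q}=gY_i$ and $z_{i+q}=gz_i$. Call the step $i$ *short* if $d(z_i,z_{i+1})\le L$, and *long* otherwise. For a short step, (10) and (8) give $h_i\in\Gamma'$ and $j_i>0$ with
$$Y_i=h_iY,\qquad Y_{i+1}=h_ia^{j_i}Y.$$
By (7), $z_i$ and $z_{i+1}$ lie within $L+4\beta$ of $h_io$ and $h_ia^{j_i}o$ respectively. If step $i+1$ is also short, (9) forces $h_{i+1}=h_ia^{j_i}$.

If all steps are short, the same reasoning gives $gh_0=h_q\in h_0\langle a\rangle$. Then $g$ is conjugate in $\Gamma'$ to a power of $a$.

If some step is long, divide a period into runs of $r\ge0$ short steps, each followed by one long step. By (8), applied to the two ends of a run, $\Phi$ increases along it by at least $r\phi(a)-D_1$. By (5), it increases along a long step by more than $\phi(a)+D_1$. Summing gives $\phi(g)>q\,\phi(a)$, so $\psi(g)>0$. ∎

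**Proof of Theorem 2 for $n=3$.** By [Ag2], $M_0$ has a finite cover that is the mapping torus of an orientation-preserving pseudo-Anosov map of a closed orientable surface $S$. Write its group as $\Gamma=\Pi\rtimes\langle t\rangle$ with $\Pi=\pi_1S$, and let $\phi\colon\Gamma\to\mathbb Z$ have kernel $\Pi$ and $\phi(t)=1$.

*A combinatorial model.* We use the following standard facts about invariant train tracks [BH], [PH]. There is a connected finite graph $\tau\subset S$ with $\pi_1\tau\to\Pi$ onto. There is a map $f\colon\tau\to\tau$, homotopic in $S$ to the monodromy, that takes vertices to vertices and edges to possibly trivial edge paths. For every edge $e$ and $j\ge1$, the path $f^j(e)$ is a train path, so its lifts to the universal cover of $S$ are embedded.

Let $\tilde\tau$ be the preimage of $\tau$ in that cover; it is connected. Choose $t$ and a lift $\tilde f$ so that $\tilde f(\pi x)=t^{-1}\pi t\,\tilde f(x)$ for $\pi\in\Pi$. Put
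$$T=\Gamma\times_\Pi\tilde\tau,\qquad F[g,x]=[gt,\tilde f(x)].$$
The group $\Gamma$ acts freely on the graph $T$, with finitely many orbits of cells, and $F$ is equivariant.

Draw an *arrow* from each vertex $v$ to $F(v)$, and from each edge $e$ to each edge of $F(e)$. A *route* is a directed path of arrows. Each arrow raises the index of the component of $T$ by one, and the paths $F^j(e)$ are embedded. Hence
$$\text{there is at most one route from one given cell to another.}\tag{11}$$
Say that $g$ is *periodic at* the cell $x$ if there is a route of positive length from $x$ to $gx$.

Choose representatives in $\tilde\tau$ for the orbits of cells. The arrows leaving them end at translates of representatives by finitely many elements of $\phi^{-1}(1)$. Put these elements in $E$. An element periodic at $x$ then has the form (4), with $h$ depending only on $x$. Enlarge $E$ so that the elements represented by closed orbits of the suspension flow are also positive. This is done by cutting each orbit where it crosses the fiber.

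*The homomorphism.* Each vertex has one outgoing arrow, so the elements periodic at vertices determine only finitely many closed geodesics. The closed orbits of the flow determine infinitely many. Choose $\gamma$ represented by a closed orbit whose geodesic is not among the former. Apply Lemma 3 to obtain $\Gamma'$, $a$ and $\psi$.

The class $\psi$ is nonzero. It is nonnegative on all closed orbits of the lifted flow, and it vanishes on one of them. By Fried [Fd], the classes that are nonnegative on all closed orbits form the closed fibered cone containing $\phi$, so $\psi$ lies on the boundary of that cone. By Thurston [Th], such a class is not fibered. By Stallings [St], its kernel is not finitely generated.

*The corank.* We use a standard argument, as in [Lu]. Since $\Gamma'$ is finitely presented, it is an HNN extension, dual to $\psi$, of a finitely generated group $A\le\ker\psi$ along finitely generated subgroups [BS]. One of the two associated subgroups, say $A_1$, is proper in $A$, because otherwise $\ker\psi=A$.

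By separability there is a finite quotient of $\Gamma'$ in which $A_1$ and $A$ have different images. Let $\Delta$ be its kernel. The quotient of the Bass–Serre tree by $\Delta$ has at least twice as many edges as vertices. So $\Delta$ maps onto a free group of rank at least 2, and $\psi|_\Delta$ factors through this group. Rescale $\psi$ so that $\psi(\Delta)=\mathbb Z$. Schreier's formula gives $\operatorname{cr}(\Delta_k)\ge k+1$.

*Heights.* Put $K=\Delta\cap\ker\psi$. Choose an integer-valued function $\eta_0$ on the cells of $T$ with $\eta_0(gx)=\eta_0(x)+\psi(g)$ for $g\in\Delta$. Define the *height* $\eta(x)$ as the minimum of $\eta_0$ over the cells reachable from $x$, including $x$. The minimum exists, since $\Delta\backslash T$ is finite and $\psi\ge0$ on periodic elements of $\Delta$.

The height transforms like $\eta_0$ and does not decrease along arrows. There are finitely many $K$-orbits of cells of each height. By Lemma 3, every periodic element of $K$ has as its axis a translate of the axis $\ell$ of $\gamma$. By the choice of $\gamma$, no element of $K$ is periodic at a vertex. Hence
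$$\eta(F^jv)\to\infty\quad\text{for every vertex }v.\tag{12}$$

A *first return* of an edge $e$ is a route of positive length from $e$ to the orbit $Ke$ that meets $Ke$ only at its ends. We claim that
$$\text{each edge has at most one first return.}\tag{13}$$
Suppose two first returns end at $ge$ and $he$. All the elements $g^jh$, $j\ge0$, lie in $K$ and are periodic at $e$. Their axes are translates of $\ell$ meeting a fixed ball, so two of them coincide. A nontrivial power of $g$ preserves this common axis, so it is the axis of $g$, and then $h$ preserves it too. Thus $gh=hg$. Concatenating the two returns in either order gives a route from $e$ to $ghe$. By (11) these two routes agree. So one return is an initial segment of the other, and they are equal.

*The malnormal rank.* Let $T^+$ be the connected graph obtained from $T$ by joining each vertex $v$ to $F(v)$. Let $\omega\ge1$ bound the difference of heights across an arrow, and between an edge of $T$ and its endpoints. Choose a finite connected subgraph $U\subset T^+$ such that $KU$ contains all vertices with heights in $[0,3\omega]$ and all edges of $T^+$ between them. Fix $1\ne u_0\in K$ and $s\in\Delta$ with $\psi(s)=1$. The set
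$$\{u\in K:uU\cap U\ne\emptyset\}\cup\{u_0,s^k\}$$
is finite, of size bounded independently of $k$. Let $B\le\Delta_k$ be a malnormal subgroup containing it. It remains to show that $B=\Delta_k$.

We colour the vertices of height at most $3\omega$ by points of $\Delta_k/B$. A vertex of $uU$, $u\in K$, with height in $[0,3\omega]$ receives the colour $uB$. This is well defined, and adjacent vertices in this range of heights receive the same colour. A vertex $v$ of negative height receives the colour of the first $F^jv$ of nonnegative height, which exists by (12). The colouring is $K$-equivariant, and $v$ and $F(v)$ have the same colour whenever both are coloured.

Call an edge of $T$ of height at most $2\omega$ *bad* if its endpoints have different colours. A bad edge $e$ has height less than $\omega$. The edges of $F(e)$ therefore have height less than $2\omega$, and the ends of the path $F(e)$ have the same colours as the ends of $e$. So there is an arrow from $e$ to a bad edge.

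Suppose bad edges exist. From each, only finitely many $K$-orbits of bad edges are reachable. Choose a bad edge $e$ for which this number is least. Then every bad edge reachable from $e$ can reach $Ke$. In particular $e$ has a first return $e=e_0,e_1,\dots,e_p=ge$.

By (13), no edge of $F(e_i)$ other than $e_{i+1}$ is bad, and $e_{i+1}$ occurs just once in $F(e_i)$. So all the $e_i$ have the same unordered pair of endpoint colours. Hence $g^2$ fixes two distinct points of $\Delta_k/B$. But $\phi(g^2)=2p>0$, which contradicts malnormality. There are no bad edges.

The colouring is therefore constant on every connected subgraph of $T^+$ whose vertices have negative height. Let $u\in K$. Choose a finite connected subgraph containing vertices $v$, $uv$ and $u_0v$. Translate it to negative height by an element $x=s^{-kj}\in B$. The colour of $xv$ is then fixed by both $xu_0x^{-1}$ and $xux^{-1}$. The first of these is a nontrivial element of $B$, so the colour is the coset $B$. Hence $xux^{-1}\in B$, and so $u\in B$. Thus $B$ contains $K$ and $s^k$, and $B=\Delta_k$. ∎
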